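# Newton summation for weighted automata: when can negative weights be removed?

Claude

*Autonomous unpublished manuscript*

**Abstract.** A ℤ-rational series of polynomial growth is ℕ-rational if and only if none of its iterated differences along a pumping pattern is a negative constant. This criterion is decidable. Its proof also establishes Douéneau-Tabot's conjecture ℕPoly ∩ ℤSF = ℕSF, so first-order definability is decidable for polyregular functions with unary output. Without the growth hypothesis, we show that ℕ-rationality is undecidable. So is the question of whether a stationary process of finite rank is a hidden Markov process.

## 1. Introduction

Let $A$ be a finite alphabet and $S$ a subsemiring of ℝ. A series $f:A^*\to S$ is *$S$-rational* if $f(w)=\lambda\mu(w)\gamma$, where $\mu$ is a morphism into square matrices over $S$, and $\lambda,\gamma$ are vectors over $S$. It has *polynomial growth* if $|f(w)|$ is bounded by a polynomial in $|w|$.

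A formula with free position variables defines a series by counting its satisfying assignments in a word. Let $\mathbb N\mathrm{Poly}_k$ and $\mathbb Z\mathrm{Poly}_k$ be the ℕ-span and ℤ-span of these series, for monadic second-order (MSO) formulas with at most $k$ free variables. First-order (FO) formulas give the *star-free* classes $\mathbb N\mathrm{SF}_k$ and $\mathbb Z\mathrm{SF}_k$. Omitting $k$ means taking the union over all $k$. The class ℤPoly consists exactly of the ℤ-rational series of polynomial growth [5, 19].

We settle three problems, all listed as open by Lopez [14].

1. Can one decide whether a ℤ-rational series is ℕ-rational? Lopez traces this problem to Karhumäki's 1977 paper [12].
2. Can one decide this for series of polynomial growth [7, Open question 5.55]?
3. Is ℕPoly ∩ ℤSF = ℕSF [7, Conjecture 7.61], and is membership in ℕSF decidable?

### Best previous results

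For one letter, Soittola [21] characterized the ℕ-rational series. For several letters, Lopez [14] answered Questions 2 and 3 positively for *commutative* series, whose values do not depend on the order of the letters. Without commutativity, he characterized ℕPoly by a well-quasi-ordering condition [15], leaving decidability open. Colcombet, Douéneau-Tabot and Lopez proved that membership in the signed class ℤSF is decidable within ℤPoly [5, Theorem V.8].

### New results

Extend $f$ linearly to the free ring $\mathbb Z\langle A\rangle$, and write $1$ for the empty word. A *witness of order $j\ge0$* for $f$ consists of words $u_0,\dots,u_j,x_1,\dots,x_j$ and an integer $c>0$ such that

$$f\big(u_0\,x_1^{n_1}(x_1-1)\,u_1\cdots x_j^{n_j}(x_j-1)\,u_j\big)=-c\quad\text{for all }n_1,\dots,n_j\ge0.\tag{1}$$

The left side is the iterated difference $\Delta_{n_1}\cdots\Delta_{n_j}f(u_0x_1^{n_1}u_1\cdots x_j^{n_j}u_j)$. A witness of order $0$ is a negative value. The nonnegative series $(|w|_a-|w|_b)^2$ has a witness with $x_1=a$, $x_2=b$ and $c=2$.

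**Theorem A.** For $f\in\mathbb Z\mathrm{Poly}_k$, the following are equivalent:

- (i) $f\in\mathbb N\mathrm{Poly}_k$;
- (ii) $f$ is ℕ-rational;
- (iii) $f$ is $\mathbb R_{\ge0}$-rational;
- (iv) $f$ has no witness of order at most $k$.

These conditions are decidable. If they hold and $f\in\mathbb Z\mathrm{SF}_k$, then $f\in\mathbb N\mathrm{SF}_k$.

Together with [5, Theorem V.8], this gives:

**Corollary B.** For every $k$, $\mathbb N\mathrm{Poly}\cap\mathbb Z\mathrm{SF}_k=\mathbb N\mathrm{SF}_k$. It is decidable whether a function in ℕPoly belongs to ℕSF.

The growth hypothesis cannot be dropped.

**Theorem C.** Deciding whether a ℤ-rational series is ℕ-rational is $\Sigma^0_1$-complete, even for strictly positive series over two letters. Deciding whether such a series is $\mathbb R_{\ge0}$-rational is also undecidable.

The next corollary answers a question of Denis and Esposito [6]. It also settles the algorithmic form of the realization problem for hidden Markov processes studied by Gilbert [10] and Heller [11].

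**Corollary D.** The following problems are undecidable, even when the input is promised to be of the stated kind.

- (a) Given a ℚ-rational probability distribution on words, is it generated by a finite probabilistic automaton?
- (b) Given a stationary process whose word probabilities form a ℚ-rational series, is it a hidden Markov process with finitely many states?

We obtain no useful complexity bound in Theorem A, and we do not address star-freeness for non-unary output.

### Method

The proof of Theorem A transfers the central idea of Paré's difference calculus [17] to automata. For a taut functor $F$, the map $F(X)\to F(X+1)$ is injective, and its complement is again a taut functor. Iterated differences therefore count things, and a Newton sum rebuilds suitable functors from these nonnegative pieces.

Here, adding a point is replaced by inserting a loop into a word, which induces an injection on runs (Lemma 2). A noncommutative Newton formula (Lemma 8) rebuilds a series from its iterated differences. The main difficulty is to make those differences nonnegative simultaneously (Lemmas 6 and 7). We use Paré's method but none of his theorems. Theorem C has a separate proof.

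## 2. Preliminaries and reduction to one proposition

We use the classical equivalence of FO definability, star-freeness, recognition by an aperiodic monoid, and recognition by a counter-free automaton [16].

A *monomial of degree $i$* is a series counting the factorizations

$$w=w_0a_1w_1\cdots a_iw_i,\qquad w_l\in L_l,$$

for fixed letters $a_l$ and regular languages $L_l$. The classes $\mathbb N\mathrm{Poly}_k$ and $\mathbb Z\mathrm{Poly}_k$ are spanned by the monomials of degree at most $k$. The same holds for the star-free classes, with star-free $L_l$. To see this, split the satisfying assignments according to their order type, their letters, and the logical types of the gaps.

Suppose a morphism $\varphi:A^*\to M$ to a finite monoid recognizes all the $L_l$. The monomial then counts the accepting runs of the following *standard automaton*:

- The states are $(l,m)$, with $0\le l\le i$ and $m\in M$.
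- The *ordinary* transitions are $(l,m)\xrightarrow{a}(l,m\varphi(a))$.
- The *jumps* are $(l-1,m)\xrightarrow{a_l}(l,1)$, for $m\in\varphi(L_{l-1})$.
- The initial state is $(0,1)$. The final states are $(i,m)$ with $m\in\varphi(L_i)$.

This proves (i)⇒(ii). The implication (ii)⇒(iii) is trivial.

**Proof of (iii)⇒(iv).** Take a nonnegative representation and trim it, so that every state lies on an accepting run. Each entry of $\mu(w)$ is then at most a constant times $f(uwv)$, for suitable fixed $u,v$. Hence the entries grow polynomially.

Suppose (1) holds. By the Perron–Frobenius theorem, there is $N\ge1$ such that each eigenvalue of each $X_i=\mu(x_i)^N$ is $1$ or has modulus less than $1$. Thus $X_i^n=P_i(n)+O(\rho^n)$, where $P_i$ is a polynomial matrix and $\rho<1$. Since $X_i^n\ge0$, each entry of $P_i$ is constant or tends to $+\infty$.

For large $n$, therefore, $X_i^{n+1}-X_i^n$ is a polynomially bounded nonnegative matrix plus $O(\rho^n)$. Summing (1) over $Nn\le n_i<N(n+1)$ gives

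$$-cN^j=\lambda\mu(u_0)(X_1^{n+1}-X_1^n)\mu(u_1)\cdots(X_j^{n+1}-X_j^n)\mu(u_j)\gamma\ \ge\ -o(1),$$

a contradiction. ∎

The remaining implications follow from the next proposition, in which classes of index $-1$ are $\{0\}$.

**Proposition 1.** Let $0\le j\le k$. Suppose $f$ has no witness of order $j$, and

$$f=f_++g,\qquad f_+\in\mathbb N\mathrm{Poly}_k,\quad g\in\mathbb Z\mathrm{Poly}_j.$$

Then $f$ has such a decomposition with $g\in\mathbb Z\mathrm{Poly}_{j-1}$. The same holds with SF in place of Poly throughout.

**Proof of Theorem A from Proposition 1.** Assume (iv). Start with $f_+=0$ and apply the proposition for $j=k,k-1,\dots,0$. This proves (i) and the star-free assertion.

To decide the conditions, search in parallel for an ℕ-representation of $f$ and for a witness. Candidate representations can be checked because equality of rational series is decidable [2]. If $f$ has a representation of dimension $d$, the left side of (1) plus $c$ satisfies a monic linear recurrence of order $d+1$ in each variable. So a candidate witness need only be checked for $0\le n_i\le d$. The proof of (iii)⇒(iv) applies to witnesses of every order, so exactly one search succeeds. ∎

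## 3. Proof of Proposition 1

Write $f_+$ and $g$ in terms of monomials. Choose a morphism $\varphi:A^*\to M$ to a finite monoid recognizing all the languages involved. In the star-free case, take $M$ aperiodic. Let $(\lambda,\mu,\gamma)$ represent $f_+$ by a disjoint union of standard automata, and extend $\mu$ linearly. Put

$$r=|M|,\qquad L=(k+1)r.$$

Call $m\in M$ *aperiodic* if $m^r=m^{r+1}$. Idempotents are aperiodic, and in the star-free case every element is.

### 3.1 An order on differences

Let $J$ be the kernel of $\mathbb Z\langle A\rangle\to\mathbb Z[M]$. It is spanned by the differences $u-v$ of words with $\varphi(u)=\varphi(v)$. We have

$$g(J^{j+1})=0,\qquad f(J^{k+1})=0.\tag{2}$$

Indeed, evaluate one of our monomials of degree at most $i$ on a product $(u_0-v_0)\cdots(u_i-v_i)$ of such differences, and expand. In each counted factorization, some factor of the product contains none of the marked letters. Exchanging $u_l$ and $v_l$ in the first such factor is a sign-reversing involution.

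With matrices ordered entrywise, define

$$\mathcal P=\{z\in J:\mu(z)\ge0\},\qquad z\succeq z'\iff z-z'\in J^2\text{ and }\mu(z-z')\ge0.$$

Both $\mathcal P$ and the preorder $\succeq$ are stable under addition and under multiplication by words on either side. If $z,z'\in\mathcal P$, then $zz'\succeq0$.

If $z_i,z_i'\in\mathcal P$ and $z_i\succeq z_i'$ for $1\le i\le j$, then

$$f(z_1\cdots z_j)\ge f(z_1'\cdots z_j').\tag{3}$$

To see this, replace one factor at a time. Each change lies in $J^{j+1}$, so $g$ vanishes on it. Its image under $\mu$ is nonnegative, so $f_+$ is nonnegative on it.

### 3.2 Loops

A *list* is a finite sequence of nonempty words, called its *entries*. Lists are concatenated and compared as sequences, and $|p|$ denotes the number of entries of a list $p$. In a ring expression, a list stands for the product of its entries. A list is *homogeneous* if all its entries have the same image under $\varphi$ and that image is aperiodic.

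**Lemma 2.** Suppose $px$ is a homogeneous list, $|p|\ge L$, and $p$ and $px$ have the same last $L$ entries. Then $p(x-1)\in\mathcal P$.

*Proof.* We may assume $|p|=L$. Let $m$ be the common image of the entries. Then $\varphi(px)=m^r=\varphi(p)$, so $p(x-1)\in J$. It remains to inject the runs on $p$ into the runs on $px$, preserving both endpoints.

Call a state $(l,m')$ *stable* if $m'm=m'$. A run has at most $k$ jumps. Split $p$ into $k+1$ groups of $r$ entries. One group is read without a jump, and the state after it is stable.

Given a run on $p$, let $p=p'p''$ be the first cut at an entry boundary where its state is stable. The list $px$ begins with $p'$ and ends with $p''$, so $px=p'yp''$ with $|y|=|x|$. At this cut, insert the run on $y$ that uses only ordinary transitions. By stability, it returns to the same state.

The new run has the same first stable cut. Deleting the $|x|$ entries after that cut recovers the old run, so the map is injective. ∎

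A list $p$ with $|p|\ge2L$ determines a *walk* in a de Bruijn graph. Its successive vertices are the windows of $2L$ consecutive entries, and its edges are the windows of $2L+1$ consecutive entries.

A nonempty list $x$ is a *loop at $p$* if $|p|\ge 2L$, the list $px$ is homogeneous, and $p$ and $px$ have the same last $2L$ entries. Appending $x$ then appends a closed walk.

Loops can be slid. Let $x$ be a loop at $p=p_1p_2$, where $|p_2|=L$. Then $p_2x=x'p_2$ for some list $x'$, and $p_1x'$ has the same last $L$ entries as $p_1$. By Lemma 2,

$$p(x-1)=p_1(x'-1)p_2,\qquad p_1(x'-1)\in\mathcal P,\qquad (x'-1)p_2=p_2(x-1)\in\mathcal P.\tag{4}$$

**Lemma 3.** If $c$ is a loop at $p$, and $x$ is a loop at $ps$ for some list $s$, then $pcs(x-1)\succeq ps(x-1)$.

*Proof.* Slide $c$ as in (4). The difference becomes $\big(p_1(c'-1)\big)\big(p_2s(x-1)\big)$. Both factors lie in $\mathcal P$ by Lemma 2. ∎

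For $K\ge1$, call a loop $x$ at $p$ *$K$-deep* if the walk of $p$ can be cut into $K$ consecutive segments, each traversing every edge of the closed walk of $x$.

**Lemma 4.** Let $F$ be a finite set of nonempty words and $K\ge1$. There is a counter-free deterministic finite automaton over the alphabet $F$ whose state stores a list, initially empty, with the following property. On homogeneous input, each step appends the entry just read, and then possibly replaces the resulting list $px$ by $p$, where $x$ is a $K$-deep loop at $p$.

*Proof.* Store the first $2L$ entries. From then on, divide the stored walk into a *frozen* initial part and an *active* simple path. Also keep a counter in $\{0,\dots,K\}$, initially zero, for each simple cycle of the finite de Bruijn graph over $F$.

A new entry extends the active path by one edge. If this closes a simple cycle, inspect that cycle's counter.

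- If the counter equals $K$, delete the cycle.
- Otherwise, increment the counter, freeze the whole walk, and start a new active path at its endpoint.

There are boundedly many increments, and each freezes boundedly many edges. So there are finitely many reachable states. A deleted cycle has $K$ disjoint occurrences in the frozen part, so it is $K$-deep.

For counter-freeness, start in any state and repeatedly read a nonempty input $v$. We must show that the state after each copy is eventually constant. Deletion does not change the final vertex. So eventually every copy of $v$ traces the same closed walk $\omega$, and no further freezing occurs.

At that stage, let $o$ be the first vertex of the active path that lies on $\omega$. The part of the active path up to $o$ is never deleted. Whenever $\omega$ arrives at $o$, the active path is cut back to exactly that part. The state is therefore the same at these moments in all later copies of $v$, and hence at the ends of these copies. ∎

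### 3.3 Trees and normal forms

A *tree of height $0$* is a letter. A *tree of height $h+1$* is a nonempty sequence of trees of height $h$, called its children. If there are at least three children, we require their yields to form a homogeneous list. The *yield* of a tree is the word spelled by its leaves.

Let $W_h$ be the set of yields of trees of height $h$, so $W_h\subseteq W_{h+1}$. Simon's factorization forest theorem [20] gives every nonempty word a tree of bounded height in which any three or more siblings have a common idempotent image. After padding with unary nodes, this shows that $W_H=A^+$ for some $H$.

When $M$ is aperiodic, we need the FO version of this theorem, due to Bojańczyk, Daviaud and Krishna [4]:

> For some $H$, one can choose a tree of height $H$ for every nonempty word so that, for each $h$, the last positions of the nodes of height $h$ are FO-definable.

We recall the argument. Replace letters by their images, and consider words over a set $G\subseteq M$ generating a semigroup $S$. Induct lexicographically on $(|S|,|G|)$. If $|G|=1$, one internal node suffices.

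Otherwise $S$ is not a group, so some $m\in G$ satisfies $mS\ne S$ or $Sm\ne S$. By symmetry, assume $mS\neq S$. Cut the word into maximal blocks in $m^+$ and $(G\setminus\{m\})^+$, and build their trees by induction. Pair each $m$-block with the following block. The images of these pairs lie in the proper subsemigroup $mS$, so induction applies to the sequence of pairs. Attach the at most two leftover blocks by binary nodes, and pad with unary nodes. All of this is FO-definable, because the image of a factor in an aperiodic monoid is FO-definable from its endpoints.

Fix a suitable $H$. For $h\ge0$, let $\mathcal C(h,K)$ be the set of finite, possibly empty, sums of elements

$$u\,p(x-1)\,v,$$

where $u,v\in A^*$, the list $x$ is a $K$-deep loop at $p$, and all entries of $px$ lie in $W_h$. Put $\mathcal C(-1,K)=\{0\}$. These sets lie in $\mathcal P$. They increase with $h$ and decrease with $K$.

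**Lemma 5.** Fix $K$. There are finite sets $F_h\subseteq W_h$ such that every tree of height $h$, with yield $w$, has a *normal form* $\bar w\in F_h$ satisfying $w-\bar w\in\mathcal C(h-1,K)$.

*Proof.* A letter is its own normal form. Given $F_h$, let $\mathcal A_h$ be the automaton of Lemma 4 for $F_h$ and $K$. For a tree of height $h+1$, feed the normal forms of its children to $\mathcal A_h$. Define its normal form to be the product of the final stored list. These products form a finite set $F_{h+1}$.

By telescoping, replacing the children by their normal forms subtracts an element of $\mathcal C(h-1,K)$. It also preserves their images under $\varphi$. If there are at most two children, $\mathcal A_h$ deletes nothing. Otherwise its input is homogeneous, and each deletion subtracts an element of $\mathcal C(h,K)$. The final list is a nonempty subsequence of the input, so its product lies in $W_{h+1}$. ∎

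### 3.4 Uniform positivity

A *pump of height $h$* is a sequence

$$\pi(n)=u\,t\,x^n(x-1)\,v\qquad(n\ge0),$$

where $u,v\in A^*$, $|t|=2L$, the list $x$ is a loop at $t$, and the entries of $tx$ lie in $W_h$. By Lemmas 2 and 3 and the definition of depth,

$$\pi(n)\in\mathcal P,\qquad \pi(n+1)\succeq\pi(n),\qquad \pi(n)\in\mathcal C(h,K)\ \text{ for }n\ge K.\tag{5}$$

In the next lemma, it is essential that $\Pi$ does not depend on $n$.

**Lemma 6.** For all $h\ge0$ and $K\ge1$, there is a finite set $\Pi$ of pumps of height $h$ with the following property. For each $n\ge1$ and all sufficiently large $K'$, every $z\in\mathcal C(h,K')$ satisfies

$$z\succeq z'+\sum_l\pi_l(n)$$

for some $z'\in\mathcal C(h-1,K)$ and some finite family of pumps $\pi_l\in\Pi$.

*Proof.* Take the sets of Lemma 5 for $K$, and put $b=|F_h|^{2L}$. Let $\Pi$ consist of the pumps with $u,v\in F_H\cup\{1\}$, with all entries of $tx$ in $F_h$, and with $|x|\le b$. Let $K'\ge nb$. It suffices to treat $z=u\,p(x-1)\,v$, where $x$ is $K'$-deep at $p$.

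*Step 1: bound the entries.* Fix one tree of height $h$ for each word of $W_h$, and hence one normal form. Applying this map entrywise preserves homogeneity, loops and $K'$-depth, and commutes with sliding. In the notation of (4),

$$\begin{aligned}p(x-1)-\bar p(\bar x-1)={}&(p_1-\bar p_1)\cdot(x'-1)p_2\\&+\bar p_1(x'-\bar x')p_2\\&+\bar p_1(\bar x'-1)\cdot(p_2-\bar p_2).\end{aligned}$$

By Lemma 5 and telescoping, the elements $p_1-\bar p_1$, $x'-\bar x'$ and $p_2-\bar p_2$ lie in $\mathcal C(h-1,K)$. So the middle term lies in $\mathcal C(h-1,K)$. By (4), each of the other two terms is a product of two elements of $\mathcal P$, and hence is $\succeq0$. We may therefore assume that all entries of $px$ lie in $F_h$.

*Step 2: bound the loop.* The de Bruijn graph now has $b$ vertices. If $|x|>b$, a repeated vertex gives $x=x_1cx_2$, where $c$ is a loop at $px_1$ and $0<|c|<|x|$. Then

$$p(x-1)=px_1(c-1)x_2+p(x_1x_2-1).$$

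Both new loops use only edges of the old one, so both are $K'$-deep. By induction on $|x|$, we may assume $|x|\le b$.

*Step 3: extract a power of the loop.* Let $t$ be the last $2L$ entries of $p$. The walk of $tx^n$ has $N=n|x|\le K'$ edges. By depth, these edges occur in order in the walk of $p$: choose the $i$-th edge in the $i$-th segment.

Each gap between consecutive chosen edges is a closed walk. So is the gap after the last one, since $p$ ends at $t$. Thus

$$p=p_0\,t\,y_1c_1\cdots y_Nc_N,$$

where the $y_i$ are single entries, $y_1\cdots y_N=x^n$, and each $c_i$ is empty or a loop at the preceding prefix. Delete the $c_i$ from right to left. The final vertex remains $t$, so Lemma 3 applies at each step. It gives

$$u\,p(x-1)\,v\succeq up_0\cdot tx^n(x-1)\cdot v.$$

*Step 4: bound the contexts.* By Lemma 5, every word $w$ has some $\hat w\in F_H\cup\{1\}$ with $w-\hat w\in\mathcal P$. Since $tx^n(x-1)\in\mathcal P$, the last expression is $\succeq\widehat{up_0}\cdot tx^n(x-1)\cdot\hat v$. This is $\pi(n)$ for a pump $\pi\in\Pi$. ∎

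**Lemma 7.** If $j\ge1$, there is $K$ such that $f(z_1\cdots z_j)\ge0$ for all $z_1,\dots,z_j\in\mathcal C(H,K)$.

*Proof.* First consider pumps $\pi_1,\dots,\pi_j$, and put

$$D(n_1,\dots,n_j)=f\big(\pi_1(n_1)\cdots\pi_j(n_j)\big).$$

By (3) and (5), this integer-valued function is nondecreasing in each variable. Suppose $D(n,\dots,n)<0$ for all $n$. Then the diagonal equals a negative constant from some $n_0$ on. By monotonicity, $D$ equals that constant whenever all $n_i\ge n_0$. Absorbing the $n_0$-th powers into the contexts gives a witness of order $j$, contrary to hypothesis. Hence

$$f\big(\pi_1(n)\cdots\pi_j(n)\big)\ge0\quad\text{for all sufficiently large }n.\tag{6}$$

We now show that, for each $(h_1,\dots,h_j)\in\{-1,\dots,H\}^j$, there is $K$ such that $f(z_1\cdots z_j)\geq 0$ whenever $z_i\in\mathcal C(h_i,K)$. We induct on $\sum h_i$. The claim is trivial if some $h_i=-1$. Otherwise, make the following choices in order.

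1. Choose $K$ that works for every tuple obtained by lowering one $h_i$ by one.
2. Let $\Pi_i$ be the finite set given by Lemma 6 for $(h_i,K)$.
3. Choose $n\ge K$ such that the inequality in (6) holds for all tuples in $\Pi_1\times\dots\times\Pi_j$.
4. Choose $K'$ large enough for Lemma 6, for this $n$ and every $i$.

Let $z_i\in\mathcal C(h_i,K')$. By Lemma 6 and (3),

$$f(z_1\cdots z_j)\ge f\Big(\prod_{i=1}^j\Big(z_i'+\sum_l\pi_{i,l}(n)\Big)\Big),$$

with $z_i'\in\mathcal C(h_i-1,K)$ and $\pi_{i,l}\in\Pi_i$. Expand the product. The terms consisting only of pumps have nonnegative value by the choice of $n$. Every other term contains some $z_i'$, and its factor in any other position $i'$ lies in $\mathcal C(h_{i'},K)$ by (5). These terms have nonnegative value by the choice of $K$. So $K'$ works for $(h_1,\dots,h_j)$. ∎

### 3.5 Newton summation

**Lemma 8.** For each $K$, there are finite sets $Q\subset A^*$ and $Z\subset\mathcal C(H,K)$, and series $c_{z_1,\dots,z_i,q}\in\mathbb N\mathrm{Poly}_i$, such that every word $w$ satisfies

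$$w\equiv\sum_{i=0}^k\ \sum_{z_1,\dots,z_i\in Z}\ \sum_{q\in Q}c_{z_1,\dots,z_i,q}(w)\;z_1\cdots z_i\,q\pmod{J^{k+1}}.\tag{7}$$

If $M$ is aperiodic, the coefficients can be taken in $\mathbb N\mathrm{SF}_i$.

This is the analogue of Newton's formula $a^n=\sum_i\binom ni(a-1)^i$.

*Proof.* We first assign to each word $w=a_1\cdots a_n$ a sequence $q_0=1,q_1,\dots,q_n$ in a fixed finite set $Q$ of words, with two properties:

- $\delta_i(w):=q_{i-1}a_i-q_i$ lies in $\mathcal C(H,K)$.
- For each $q\in Q$, the condition $q_i=q$ on $(w,i)$ is MSO-definable, and FO-definable if $M$ is aperiodic.

In the general case, take $Q=F_H\cup\{1\}$ and let $q_i$ be a fixed normal form of $q_{i-1}a_i$. A finite automaton computes this sequence.

In the aperiodic case, use the FO-definable tree of $w$, and let $q_n$ be its normal form. For $i<n$ and $h<H$, consider the node of height $h+1$ containing position $i+1$. Feed to $\mathcal A_h$ the normal forms of those of its children that end at or before position $i$. Let $p_h(i)$ be the resulting stored list, and put

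$$q_i=p_{H-1}(i)\cdots p_0(i).$$

These words range over a finite set.

To pass from $q_{i-1}$ to $q_i$, feed $a_i$ to $\mathcal A_0$. Whenever a non-root node is completed, remove its stored list and feed the product of that list to the automaton one level higher. Apart from the appended letter $a_i$, the total product changes only through deletions of $K$-deep loops. Hence $\delta_i(w)\in\mathcal C(H,K)$.

The node boundaries are FO-definable, and each $\mathcal A_h$ is counter-free. By induction on $h$, the normal forms of the nodes and the lists $p_h(i)$ are FO-definable. So $q_i$ is FO-definable.

In both cases, let $Z$ be the finite set of all values $\delta_i(w)$. Telescoping, as for the residual transducers of [5, 15], gives

$$w=q_n+\sum_{i=1}^n\delta_i(w)\,a_{i+1}\cdots a_n.$$

Apply the same identity to each remaining suffix, and repeat. Products containing $k+1$ factors from $Z$ lie in $J^{k+1}$, so we obtain (7).

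Write $w_{>l}$ for the suffix after position $l$, and put $l_0=0$. The coefficient $c_{z_1,\dots,z_i,q}(w)$ counts the tuples of positions $l_1<\dots<l_i$ such that

$$\delta_{l_e-l_{e-1}}(w_{>l_{e-1}})=z_e\qquad(1\le e\le i)$$

and the sequence assigned to $w_{>l_i}$ ends in $q$. Relativizing the formulas above to suffixes expresses this condition in MSO, or in FO in the aperiodic case, with $i$ free variables. ∎

**End of the proof of Proposition 1.** Take $K$ from Lemma 7, or $K=1$ if $j=0$. By (2) and (7),

$$f=\sum_{i=0}^k\ \sum_{z_1,\dots,z_i,q}f(z_1\cdots z_iq)\;c_{z_1,\dots,z_i,q}.$$

The integer $f(z_1\cdots z_iq)$ is nonnegative whenever $i\ge j$:

- If $i>j$, then $g$ vanishes on the product and $f_+$ is nonnegative on it.
- If $i=j\ge1$, apply Lemma 7, noting that $z_jq\in\mathcal C(H,K)$.
- If $i=j=0$, use the absence of witnesses of order $0$.

So the terms with $i\ge j$ sum to an element of $\mathbb N\mathrm{Poly}_k$, and the others sum to an element of $\mathbb Z\mathrm{Poly}_{j-1}$. In the star-free case, these sums lie in $\mathbb N\mathrm{SF}_k$ and $\mathbb Z\mathrm{SF}_{j-1}$. ∎

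## 4. Undecidability: proof of Theorem C

ℕ-rationality is in $\Sigma^0_1$, since one can enumerate ℕ-representations and test equality.

For hardness we use the infinite Post correspondence problem. An instance is a pair of nonerasing morphisms $\alpha_1,\alpha_2:B^*\to\{1,2\}^*$. A solution is an infinite word $\xi$ with $\alpha_1(\xi)=\alpha_2(\xi)$. Existence of a solution is undecidable [18] and $\Pi^0_1$-complete [8]. We encode words as real numbers, as in undecidability proofs for probabilistic automata [3].

### The series

Put $A=B\times\{-1,0,1\}$. For $w\in A^*$, let $w'\in B^*$ be its first projection, and let $s(w)$ be the sum of its second coordinates. For $u=u_1\cdots u_n\in\{1,2\}^*$, put $\mathrm{val}(u)=\sum_i u_i4^{-i}$. Define

$$d(w)=\mathrm{val}(\alpha_1(w'))-\mathrm{val}(\alpha_2(w')),\qquad G_i(w)=4^{-|\alpha_i(w')|},\qquad E(w)=2^{-|w|}.$$

Our series is

$$f=d^2+G_1^2+Es^2,$$

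with pointwise products. It is strictly positive.

Appending a letter $a=(b,\sigma)$ performs the simultaneous updates

$$d\mapsto d+\mathrm{val}(\alpha_1(b))G_1-\mathrm{val}(\alpha_2(b))G_2,\quad G_i\mapsto4^{-|\alpha_i(b)|}G_i,\quad s\mapsto s+\sigma,\quad E\mapsto E/2.$$

Consider the row vector

$$y=(dG_1,\ dG_2,\ G_1^2,\ G_1G_2,\ G_2^2,\ Es^2,\ Es,\ E).$$

There are computable rational matrices $N_a$ and columns $\beta_a$ such that

$$y(wa)=y(w)N_a,\qquad f(wa)=f(w)+y(w)\beta_a.\tag{8}$$

So $f$ is effectively ℚ-rational.

Each updated coordinate of $y$ depends only on itself and later coordinates, and its own coefficient lies in $(0,\frac12]$. Multiply the $i$-th coordinate by $R^i$ for a large integer $R$. This makes the off-diagonal entries of the $N_a$ as small as we wish. We may therefore assume

$$\|vN_a\|_1\le\tfrac34\|v\|_1\quad\text{for all }v\in\mathbb R^8\text{ and }a\in A.\tag{9}$$

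### If there is no solution, then $f$ is $\mathbb Q_{\ge0}$-rational

By König's lemma, there is $n_0$ such that the two images of every word of length $n_0$ disagree at a position present in both. A first disagreement at position $i$ forces $|d|\ge4^{-i}/3$ on all extensions. So there is $\varepsilon>0$ with $f(w)\ge\varepsilon$ whenever $|w|\ge n_0$.

We now use the classical invariant-cone method [11]. Choose a rational $C>4\max_a\|\beta_a\|_\infty$, and let

$$\Gamma=\{(c,v)\in\mathbb Q\times\mathbb Q^8:c\ge C\|v\|_1\}.$$

This cone is generated over $\mathbb Q_{\ge0}$ by the sixteen vectors $(C,\pm e_i)$. It is invariant under each map $(c,v)\mapsto(c+v\beta_a,\,vN_a)$, because

$$c+v\beta_a\ge\tfrac34C\|v\|_1\ge C\|vN_a\|_1.$$

By (9), $y(w)\to0$ uniformly as $|w|\to\infty$. So there is $n_1\ge1$ such that $V(w)=(f(w),y(w))$ lies in $\Gamma$ whenever $|w|\ge n_1$.

Take the sixteen generators together with the vectors $V(w)$ for $|w|<n_1$. This finite set contains the initial vector, and its members have nonnegative first coordinate. Each letter maps each member to a nonnegative rational combination of members. The coefficients of these combinations give a $\mathbb Q_{\ge0}$-representation of $f$.

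### If there is a solution, then $f$ is not $\mathbb R_{\ge0}$-rational

Let $\xi$ be a solution, and suppose $f$ has a nonnegative real representation of dimension $D$. Put $m=2^D+1$. For $n\ge m$ and $1\le i,l\le m$, choose words $u_i,v_l$ of length $n$ as follows:

- $u_i$ projects to the first $n$ letters of $\xi$, and $s(u_i)=i$;
- $v_l$ projects to the next $n$ letters of $\xi$, and $s(v_l)=-l$.

Both $|d|$ and $G_1$ are at most $4^{-2n}$ on $u_iv_l$. Hence

$$4^nf(u_iv_l)\longrightarrow(i-l)^2\qquad(n\to\infty).$$

Each matrix $\big(4^nf(u_iv_l)\big)_{i,l}$ is a sum of $D$ nonnegative matrices of rank at most one. The summands are bounded. Passing to a subsequence gives

$$\big((i-l)^2\big)_{i,l}=R_1+\dots+R_D,$$

with each $R_q$ nonnegative and of rank at most one.

A standard support argument (compare [1]) rules this out. Since $m>2^D$, there are two rows $i\ne l$ that are nonzero in exactly the same summands. Some $R_q$ has a positive $(i,l)$ entry. Its row $l$ is then a positive multiple of its row $i$, so its $(l,l)$ entry is positive. This contradicts the zero diagonal.

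### Integer weights and two letters

Let $e$ be a common denominator of the representation (8), including its initial vector. Then $F(w)=e^{|w|+1}f(w)$ is effectively ℤ-rational and strictly positive. This rescaling preserves and reflects $\mathbb Q_{\ge0}$-rationality and $\mathbb R_{\ge0}$-rationality.

By a theorem of Fliess [9], a $\mathbb Q_{\ge0}$-rational series with values in ℕ is ℕ-rational; see [2, Chapter 7, Theorem 2.2]. So $F$ is ℕ-rational if the instance has no solution, and it is not even $\mathbb R_{\ge0}$-rational otherwise.

Finally, encode the letters of $A$ by distinct binary words of equal length, giving a morphism $\kappa$. Put $F'(\kappa(w))=F(w)$, and $F'=1$ outside $\kappa(A^*)$. An automaton for $F$ yields one for $F'$ over the same semiring: subdivide its transitions, and add a deterministic automaton for the complement of $\kappa(A^*)$. Conversely, $F=F'\circ\kappa$. So $F'$ satisfies the same dichotomy. ∎

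## 5. Stochastic realization: proof of Corollary D

Take the binary series $F'$ just constructed. For a sufficiently small rational $\theta>0$, normalizing $\theta^{|w|}F'(w)$ gives a probability distribution $p$ on $\{0,1\}^*$. It has a computable rational representation $(\lambda,\mu,\gamma)$ for which

$$R=\sum_w\mu(w)=(I-T)^{-1},\qquad T=\mu(0)+\mu(1),$$

converges absolutely, and $\lambda R\gamma=1$. The series $p$ is $\mathbb R_{\ge0}$-rational exactly when $F'$ is.

**(a)** A probabilistic automaton is a nonnegative representation. Conversely, take a trim nonnegative representation of $p$. Its sum $R$ converges because $\sum_w p(w)=1$. The vector $\tau=R\gamma$ is strictly positive and satisfies $T\tau+\gamma=\tau$. Conjugating by $\mathrm{diag}(\tau)$ therefore gives a probabilistic automaton. So $p$ is generated by a probabilistic automaton exactly when it is $\mathbb R_{\ge0}$-rational, and Section 4 applies.

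**(b)** Add a letter $\#$, put $\mu(\#)=\gamma\lambda$, and define

$$P(v)=\frac{\lambda R\,\mu(v)\,R\gamma}{\lambda R^2\gamma},\qquad v\in\{0,1,\#\}^*.$$

The numerator equals $\sum_{u,u'\in\{0,1\}^*}\tilde p(uvu')$, where $\tilde p(w_0\#\cdots\#w_l)=\prod_ip(w_i)$. So $P$ is nonnegative and depends only on $p$, not on its representation.

The matrix $U=T+\gamma\lambda$ satisfies $\lambda RU=\lambda R$ and $UR\gamma=R\gamma$. Hence $P$ has value $1$ on the empty word, and

$$\sum_aP(av)=P(v)=\sum_aP(va).$$

Thus $P$ defines a stationary process, and it is effectively ℚ-rational.

If this process is hidden Markov, then $P$ is $\mathbb R_{\ge0}$-rational, and so is $p(w)=(\lambda R^2\gamma)\,P(\#w\#)$.

Conversely, if $p$ is $\mathbb R_{\ge0}$-rational, use a trim nonnegative representation in the formula for $P$. Conjugation by $\mathrm{diag}(R\gamma)$ makes $U$ stochastic, the initial vector stationary, and the final vector all ones. This is a finite hidden Markov model. So the process is hidden Markov exactly when $F'$ is $\mathbb R_{\ge0}$-rational, which is undecidable. ∎
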